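\documentclass[reqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,esint,hyperref}
\allowdisplaybreaks
\newtheorem{thm}{Theorem}[section]
\newtheorem{mthm}[thm]{Main Theorem}
\newtheorem{mprop}[thm]{Main Proposition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\g}{\gamma}
\newcommand{\ep}{\epsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\sA}{\mathsf A}
\newcommand{\sB}{\mathsf B}
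\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\step}[1]{\par\smallskip\noindent\textsf{#1}}

\begin{document}
\title[The multilinear Hilbert--Carleson operator along curves]{The multilinear Hilbert--Carleson operator along curves\\ \normalsize Real exponents and resonant phases}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the operator
$$\sup_{P\in V}\Big|\,\mathrm{p.v.}\int_\R\prod_{j=1}^nf_j(x-a_jt^{\alpha_j})\,e^{iP(t)}\,\frac{dt}t\Big|,$$
where $n\ge2$, the $\alpha_j$ are distinct nonzero real numbers, and $V$ is spanned by finitely many real powers of $t$. The phases may resonate with the curve. Under a compatibility condition on the parities of the powers, we prove $L^{p_1}\times\dots\times L^{p_n}\to L^r$ bounds for all H\"older exponents with $1<p_j<\infty$ and $r>\frac12$. The condition always holds in the non-resonant case, and for integer exponents with arbitrary polynomial phases. For two functions and one monomial phase it is also necessary for the maximally truncated operator. B\'enyi, Hu and Lie treated the case of two functions and one non-resonant monomial.
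\end{abstract}
\maketitle

\section{Introduction}

For $\alpha\ne0$, a \emph{signed power} $[t]^\alpha$ is either the even function $|t|^\alpha$ or the odd function $\sgn(t)|t|^\alpha$. Our operator is built from:
\begin{itemize}
\item a \textsf{curve} $\g_j(t)=a_j[t]^{\alpha_j}$, $1\le j\le n$, with $a_j\neq0$ and pairwise distinct $\alpha_j\in\R\setminus\{0\}$;
\item a real space $V$ of \textsf{phases}, spanned by finitely many signed powers with distinct exponents;
\item a \textsf{kernel} $\cK\in C^1(\R\setminus\{0\})$ with $|t\cK(t)|\le1$, $|t^2\cK'(t)|\le1$ and $|\int_{a<|t|<b}\cK|\le1$ for all $0<a<b$.
\end{itemize}
The main example of a kernel is $1/t$. We define the \emph{multilinear Hilbert--Carleson operator along $\vec\g$} by
\begin{equation}\label{C}
\cC\vec f(x):=\sup_{P\in V}\ \sup_{0<a<b}\Big|\int_{a<|t|<b}\prod_{j=1}^nf_j(x-\g_j(t))\,e^{iP(t)}\,\cK(t)\,dt\Big|.
\end{equation}
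It dominates the corresponding supremum of principal values. We also set
$$\cM_k\vec f(x):=2^{-k}\int_{2^k\le|t|<2^{k+1}}\prod_{j=1}^n|f_j(x-\g_j(t))|\,dt,\qquad k\in\Z.$$

\subsection{Statement of the main result}

Modulating $f_j$ by a polynomial adds powers of $\g_j$ to the phase. The next condition asks that this never force one exponent to occur with both parities.

\begin{defn}\label{coh}
The pair $(\vec\g,V)$ is \emph{coherent} if there are integers $D_j\ge0$ and a space $W\supseteq V$, spanned by finitely many signed powers with distinct exponents, such that
\begin{enumerate}
\item $\g_j^{\,d}\in W$ for $1\le d\le D_j$;
\item the numbers $(D_j+1)\alpha_j$ are pairwise distinct, and none of them is an exponent of $W$.
\end{enumerate}
\end{defn}

\begin{mthm}\label{main}
Let $n\ge2$ and let $(\vec\g,V)$ be coherent. Then
\begin{equation}\label{bound}
\|\cC\vec f\|_{L^r}\lesssim_{\vec\g,V,\vec p}\ \prod_{j=1}^n\|f_j\|_{L^{p_j}},\qquad \frac1r=\sum_{j=1}^n\frac1{p_j},
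\end{equation}
whenever $1<p_j<\infty$ and $r>\frac12$. More generally, \eqref{bound} holds in the interior $\mathcal R$ of the set of $(\frac1{p_1},\dots,\frac1{p_n})\in(0,1)^n$ for which the averages $\cM_k$ obey it uniformly in $k$.
\end{mthm}

Taking for $\cK$ a bump at one scale shows that, for this class of kernels, $\mathcal R$ cannot be replaced by a larger open subset of $(0,1)^n$.

\begin{rem}\label{examples}
Coherence holds in each of the following situations.
\begin{itemize}
\item \textsf{Non-resonant phases:} no $\alpha_j$ is an exponent of $V$, and the parities are arbitrary. Take $W=V$ and $D_j=0$.
\item \textsf{Polynomial phases:} the $\g_j$ are monomials with integer exponents and $V$ is spanned by any such monomials. Thus the full polynomial Carleson theorem holds along $(t,t^2,\dots,t^n)$.
\item \textsf{Even powers:} all signed powers are even, and the exponents are arbitrary. Consequently \eqref{bound} needs no coherence hypothesis if $\cK$ has cancellation on each half-line separately, as $|t|^{-1+i}$ does.
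\end{itemize}
In the last two cases, group together the $\alpha_j$ whose ratios are positive rationals. In each group choose the $D_j$ so that the numbers $D_j\alpha_j$ coincide and exceed all exponents of $V$ in modulus. Let $W$ be spanned by $V$ and the functions in (1).
\end{rem}

In the setting of \cite{BHL} we obtain a complete answer for every curve with $\alpha_1\ne\alpha_2$.

\begin{cor}\label{iff}
Let $n=2$, $\cK(t)=1/t$, $V=\R\cdot[t]^{\alpha_3}$ and $1<p_1,p_2<\infty$. Then \eqref{bound} fails if and only if, for some ordering $\{i,j\}=\{1,2\}$, we have $\alpha_3=\alpha_i$ and one of the following holds:
\begin{enumerate}
\item $[t]^{\alpha_3}$ and $\g_i$ have opposite parities;
\item $\alpha_j=2\alpha_i$ and $\g_j$ is odd.
\end{enumerate}
\end{cor}

\begin{rem}
We do not treat curves with two equal exponents, or the boundary of $\mathcal R$. We do not claim that coherence is necessary outside Corollary \ref{iff}.
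\end{rem}

\subsection{Motivation and historical background}

\step{I) No modulation.} The curved bilinear Hilbert transform was studied by Li \cite{Li}, Li and Xiao \cite{LX}, and Lie \cite{Lie18}. Hu and Lie \cite{HL1,HL2} treated three functions. Guo, Li and Zhan \cite{GLZ} obtained the range $r>\frac12$ for every $n$ and positive integer exponents, and showed that this threshold cannot be lowered in general. They use the smoothing inequality of \cite{KMPWW} in the form given by Becker and Krause \cite{BK}. That inequality is specific to polynomial curves. For $n\ge4$ and general real exponents, even the case $V=\{0\}$ of Main Theorem \ref{main} appears to be new.

\step{II) Non-resonant phases.} The closest earlier result is the theorem of B\'enyi, Hu and Lie \cite{BHL}. It gives \eqref{bound}, without maximal truncations, for $n=2$, $\cK=1/t$ and one phase $[t]^{\alpha_3}$ with $\alpha_3\notin\{\alpha_1,\alpha_2\}$. The non-resonant problem for larger $n$ is described there as work in progress. The flat case $\alpha_1=\alpha_2$ with a non-resonant phase is the subject of \cite{BBLV}.

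\step{III) Resonant phases.} For one function and $\g_1(t)=t$, these are the theorems of Carleson \cite{Ca} and Lie \cite{Lie20}; see also \cite{Fe,ZK}. Guo \cite{Guo} showed that the phase $\lambda|t|$ gives an unbounded operator. This is obstruction (1) in Corollary \ref{iff}. Obstruction (2) comes from quadratic symmetries of the kind noted by Roos \cite{Ro}. For linear Radon transforms with resonances of degree one, see Hsu and Lie \cite{HsL}.

\subsection{Plan of the proof; main ideas}

Main Theorem \ref{main} follows from a distributional estimate.

\begin{mprop}\label{mp}
Let $B\ge1$, and let $L$ be an integer that is large in terms of $B$. Let $|f_j|\le\one_{F_j}$, $F=\bigcup_jF_j$ and $\sigma_j\ge2^{-L/5}$. Outside a set of measure at most
$$C_BL^{-B}|F|+CL\sum_{j:\,\sigma_j<1}|F_j|/\sigma_j$$
we have
$$\cC\vec f\le C\sum_{|k|\le CL}\cM_k\vec f+CL^{4n}\prod_j\sigma_j+C_BL^{-B}.$$
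The constant $C$ does not depend on $B$.
\end{mprop}

When $|t|\sim2^k$ and $|k|$ is large, the functions $f_j$ are sampled at widely separated scales. As in \cite{BHL}, we accept gains that are limited by this separation. The argument has four parts.
\begin{itemize}
\item Section \ref{SL} solves a sublevel set problem for local frequencies. Additive combinatorics shows that a solution is a polynomial plus a bracket form. Curvature then removes the brackets.
\item Section \ref{SS} proves a smoothing inequality by induction on $n$. Smoothing for $n-1$ functions makes the local frequencies of $n$ functions independent, so that Section \ref{SL} applies to them.
\item Section \ref{INV} proves an inverse theorem for all scales at once. A scale can contribute only if every $f_j$ carries a polynomial phase and these phases together cancel $P$.
\item Section \ref{TR} estimates one tree with a very small exceptional set. This permits a union bound over all trees in Section \ref{END}.
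\end{itemize}

Several ideas are borrowed. Sublevel sets of local frequencies appear in the work of Christ \cite{Ch} and, as time-frequency correlation sets, in \cite{HL1,BHL}. Lemma \ref{F} adapts the symmetry argument of Green and Tao \cite{GT1}, and Lemma \ref{P} follows the idea of their factorization theorem \cite{GT2}. Combining the selection of large coefficients with exponential distributional estimates goes back to Carleson \cite{Ca}. Rows of trees are due to Fefferman \cite{Fe}. Paraproducts related to those of Section \ref{TR} are treated in \cite{GLZ}. The one deep result that we quote is Lemma \ref{LSS}.

\section{Set-up for the problem: preliminaries}

\subsection{Notation and standard facts}
Fix $W$ and $D_j$ as in Definition \ref{coh}. Constants may depend on $\vec\g$ and $W$. For $X\ge3$ we write
$$X^\#=\exp(C(\log X)^C),\qquad\omega(X)=C\exp(-c(\log X)^c),$$
where $C,c>0$ may change from one occurrence to the next. In a hypothesis, $Y\ge X^\#$ means that this holds with a sufficiently large $C$. Note that $\omega(2^L)\lesssim_AL^{-A}$ for every $A$. Whenever we choose polynomials or frequencies depending on a point, a small error is harmless. So they can be taken from a countable family, and hence measurably.

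A \emph{weight} is a function $w$ supported in $[1,2]$ with $|w|\lesssim1$. We write $\|w\|_{BV}$ for one plus its total variation on $\R$. We use the following standard facts (see \cite{BM} for the subanalytic geometry behind the first two).
\begin{enumerate}
\item[(F1)] In a fixed finite-dimensional space of functions analytic near a compact box, $\sup|u|\lesssim\kappa^{-C}\sup_E|u|$ for every subset $E$ of the box with $|E|\ge\kappa$.
\item[(F2)] Fix finitely many functions, analytic in a variable and a parameter on compact ranges. Their linear combinations have a uniformly bounded number of intervals of monotonicity.
\item[(F3)] For real $P$ in a fixed finite-dimensional space of analytic functions, $|\int e^{iP}w|\lesssim(\|w\|_{BV}/\sup|P'|)^c$.
\end{enumerate}
To get (F3), use (F1) to discard the set where $P'$ is small, and integrate by parts using (F2).

\subsection{Discretization}
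Changing the signs of the $a_j$, we write $f_j(x+\g_j(t))$. The substitution $t\mapsto1/t$ reverses all exponents and preserves our hypotheses up to constants. So it suffices to prove Main Proposition \ref{mp} for the part $|t|\ge1$ of the integral. By monotone convergence we may assume that $F$ is bounded and that only finitely many scales and phases $P$ occur.

Order the exponents so that $\alpha_1>\dots>\alpha_n$. For $k\ge0$ put $\ell_{j,k}=2^{k\alpha_j}$. Then $\ell_{j,k}/\ell_{j+1,k}\ge R_k:=2^{c_0k}$ for some $c_0>0$. Let $\cK_k=\cK\one_{2^k\le|t|<2^{k+1}}$ and
$$T_k^P\vec f(x)=\int\prod_jf_j(x+\g_j(t))\,e^{iP(t)}\cK_k(t)\,dt,\qquad\Big\|\sum_\beta c_\beta[t]^\beta\Big\|_k=\max_\beta|c_\beta|2^{k\beta}.$$

Let $\E_s$ be conditional expectation on the dyadic intervals of \emph{generation} $s$, that is, of length $2^{-s}$. Define $s_j(k)\in\Z$ by $\ell_{j,k}\le2^{-s_j(k)}<2\ell_{j,k}$. Let $I_{j,k}(x)$ be the interval of generation $s_j(k)$ containing $x$. Put $I^*=C_0I$, where $C_0$ is a large odd integer. Thus $x+\g_j(t)$ lies in the middle third of $I_{j,k}(x)^*$ on the support of $\cK_k$.

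\subsection{Polynomial modulations}
Throughout, $\vec Q=(Q_j)$ denotes real polynomials with $\deg Q_j\le D_j$. By coherence,
$$\vec Q_x(t):=\sum_j\big(Q_j(x+\g_j(t))-Q_j(x)\big)\in W.$$
If $f_j=e^{iQ_j}g_j$ on $I_{j,k}(x)^*$ for every $j$, then
\begin{equation}\label{demod}
T_k^P\vec f(x)=e^{i\sum_jQ_j(x)}\,T_k^{P+\vec Q_x}\vec g(x).
\end{equation}
Set $\|Q\|_I=|I|\sup_{I^*}|Q'|$. The $j$-th summand of $\vec Q_x$ has $\|\cdot\|_k$ norm $O(\|Q_j\|_{I_{j,k}(x)})$.

For $I$ of generation $s$, we call $Q$ \emph{$(\delta,l)$-heavy for $f$ on $I$} if
$$\fint_{I^*}|\E_{s+l}(fe^{-iQ})|>\delta,$$
and \emph{$(\delta,l)$-light} otherwise. The left side is nondecreasing in $l$.

\section{Treatment of the sublevel sets}\label{SL}

Fix $\Delta\ge3$ and $0<\ep\le1$. In this section, a subset of a fixed bounded box is \emph{dense} if its measure is at least $1/\Delta^\#$, and $a\approx b$ means $|a-b|\le\ep\Delta^\#$. Every proof refines its sets a bounded number of times, so the constants in $\#$ stay bounded.

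We often \emph{prune} a dense set for a given projection. This means that we delete the fibers that are not dense, while keeping half of the measure. After pruning, any dense set of attained values has a dense preimage.

Write $x_{<j}=(x_1,\dots,x_{j-1})$, and let $W'$ be the space of derivatives of elements of $W$ on $[1,2]$.

\begin{prop}\label{sub}
Let $\phi_j(x_{<j};y)$ be real measurable functions, and let $u_x\in W'$ satisfy $|u_x|\lesssim1$. Suppose that
\begin{equation}\label{rel}
\sum_{j=1}^n\g_j'(t)\,\phi_j(x_{<j};x_j+\g_j(t))\approx u_x(t)
\end{equation}
on a dense set $E\subset[0,2]^n\times[1,2]$. Then there are polynomials $q_j(x_{<j};\cdot)$, of degree less than $D_j$ and with coefficients at most $\Delta^\#$, such that on a dense subset of $E$
$$\phi_j(x_{<j};x_j+\g_j(t))\approx q_j(x_{<j};x_j+\g_j(t))\qquad\text{for all }j.$$
\end{prop}

Here $n\ge1$, and $q_j=0$ if $D_j=0$. Only Definition \ref{coh} is used. So the proposition applies to any subfamily of the $\g_j$, and also with $W=\{0\}$ and all $D_j=0$.

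\subsection{Two-term relations}
A \emph{power space} is the span of finitely many functions $|s|^\rho$, $\rho\in\R$, on a compact interval $J\not\ni0$.

\begin{lem}\label{Eu}
Let $U$ be a power space and $u\in U$. Suppose that for $h$ in a set of measure $\kappa$ there is $u_h\in U$ with $|u(s)-u_h(s-h)|\le\eta$ on a subset of $J\cap(J+h)$ of measure $\kappa$. Then $u$ is uniformly within $C\eta\kappa^{-C}$ of a polynomial of degree less than $\dim U$. If $1\notin U$, then $\sup|u|\le C\eta\kappa^{-C}$.
\end{lem}

\begin{proof}
By (F2), the difference $u(s)-u_h(s-h)$ is at most $\eta$ on an interval of length $c\kappa$ on which its first $\dim U$ derivatives are monotone. On a subinterval of length $c'\kappa$, these derivatives are then $O(\eta\kappa^{-C})$.

The operator $\cL_h=\prod_\rho((s-h)\partial_s-\rho)$ annihilates $u_h(s-h)$. So $|\cL_hu(s)|\lesssim\eta\kappa^{-C}$ on a set of $(h,s)$ of measure $\gtrsim\kappa^2$. By (F1), a bound of this form holds for all bounded $h$ and all $s\in J$. Hence $u$ is within $C\eta\kappa^{-C}$ of the kernel of the linear map $v\mapsto(\cL_hv)_h$ on $U$.

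If $v$ is in this kernel, the leading coefficient in $h$ gives $\partial^{\dim U}v=0$. Evaluating the polynomial identity $\cL_hv=0$ at $s=h$ gives $v(h)\prod\rho=0$. This proves the last claim.
\end{proof}

We quote the following result of Leng, Sah and Sawhney \cite[Lemma A.1]{LSS}. It rests on Sanders' bounds \cite{Sa}. Braces denote fractional parts.

\begin{lem}\label{LSS}
Let $H_1,\dots,H_4\subset\{1,\dots,N\}$ and $\psi_i:H_i\to\R$. Suppose that at least $N^3/\Delta$ solutions of $h_1+h_2=h_3+h_4$, $h_i\in H_i$, satisfy
$$\|\psi_1(h_1)+\psi_2(h_2)-\psi_3(h_3)-\psi_4(h_4)\|_{\R/\Z}\le\eta.$$
Then there are $d\lesssim\log^C\Delta$ and real $c_i,\zeta_i,c$ such that $\|\psi_1(h)-c-\sum_{i\le d}c_i\{\zeta_ih\}\|_{\R/\Z}\lesssim\eta$ for at least $N/\Delta^\#$ elements $h\in H_1$.
\end{lem}

A \emph{bracket form} is a function $z\mapsto\mathbf c\cdot\{\zeta z\}$ with $\mathbf c,\zeta\in\R^d$ and $d\lesssim\log^C\Delta$.

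\begin{lem}\label{F}
Suppose that $\phi(z)-\phi^\circ(y)\approx p_{z-y}(y)$ on a dense set of $(z,y)$, where each $p_h$ is a polynomial of degree at most $D$. Then, on a dense set of the attained $z$, $\phi$ is $\approx$ the sum of a bracket form and a polynomial of degree at most $D+1$.
\end{lem}

\begin{proof}
\step{Step I: Lowering the degree.} Let $D\ge1$, write $p_h(y)=\sum_ic_i(h)y^i$, and prune for $z-y$. Two applications of Cauchy--Schwarz give a dense set of $(h,h_0,e,y)$ with
$$p_h(y)-p_{h_0}(y)\approx p_{h-e}(y+e)-p_{h_0-e}(y+e).$$
By (F1), this holds coefficientwise for a dense set of $(h,h_0,e)$. Fix $h_0$, put $a=h-e$, and compare the coefficients of $y^{D-1}$. For some functions $u,v,w$ we get
$$h\,c_D(a)\approx u(a)+v(h)+w(h-a)$$
on a dense set of $(a,h)$.

By Cauchy--Schwarz, there is a dense set of pairs of such points with $h-a=h'-a'$. Fix the value of $a+h'=a'+h$ and subtract the two relations. For some function $\tilde u$ this gives
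$$a\,c_D(a')-a'c_D(a)\approx\tilde u(a)-\tilde u(a')$$
on a dense set of $(a,a')$. Choose two values of $a'$, at distance at least $1/\Delta^\#$, that share a dense set of $a$. Subtracting again gives $c_D(a)\approx\mu a+\nu$ on a dense set of attained differences.

Now subtract $\frac\mu{D+1}z^{D+1}+\nu z^D$ from $\phi$, and $\frac\mu{D+1}y^{D+1}$ from $\phi^\circ$. On a dense subset, the hypothesis then holds with $D-1$.

\step{Step II: The case $D=0$.} Two applications of Cauchy--Schwarz give $\phi(z_1)+\phi(z_2)\approx\phi(z_3)+\phi(z_4)$ for a dense set of additive quadruples of attained values. Discard a tiny set and rescale $\phi$ and $\ep$ together, so that $|\phi|\le1$. Approximate $\phi$ and its domain by step functions on a very fine grid of mesh $1/N$, and apply Lemma \ref{LSS}.

Since $c\{\zeta h\}\equiv\{c\}\{\zeta h\}+\{\lfloor c\rfloor\zeta h\}$ modulo $1$, we may take all coefficients in $[0,1]$. The integer discrepancy is then $O(d)$, and we fix it by pigeonholing. Finally, for $0\le\zeta<1$, the quantity $\{\zeta\lfloor Nz\rfloor\}$ differs from $\{\zeta Nz\}-\zeta\{Nz\}$ by a bounded integer. We fix these integers as well, at a cost $C^d\le\Delta^\#$.
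\end{proof}

\subsection{Curvature removes the brackets}

\begin{lem}\label{P}
Let $U$ be a power space on $J$. Let $\theta_2,\dots,\theta_n$ be fixed nonzero multiples of powers $|s|^{\rho_j}$, with distinct $\rho_j\notin\{0,1\}$, and let $x_2,\dots,x_n\in[0,2]$. Suppose that for each $x$ in a dense set $X\subset[0,2]$ there are $u_x\in U$, bracket forms $b_{j,x}$, and a dense set $Y_x\subset x+J$ on which
\begin{equation}\label{Prel}
\phi(y)\approx u_x(y-x)+\sum_{j\ge2}\theta_j'(y-x)\,b_{j,x}\big(x_j+\theta_j(y-x)\big).
\end{equation}
Then, for a dense set of $x\in X$, each $b_{j,x}$ is at every point of $[-C,C]$ $\approx$ one of a list of $\Delta^\#$ affine functions.
\end{lem}

\begin{proof}
Write $b_{j,x}(z)=\mathbf c_{j,x}\cdot\{\zeta_{j,x}z\}$, with a common $d$, and put $d'=2(n-1)d$. We choose a large integer $M$, and then a perfect square $G$ that is large in terms of $M$ and $d$. Both will be of size $\Delta^\#$. Put $H_i=M^{4i}$.

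\step{Step I: Slow and fast frequencies.} For fixed $x$ consider the increasing subspaces
$$\Lambda_{j,i}=\operatorname{span}_\R\{\mathbf k\in\Z^d:\ |\mathbf k|_\infty\le H_i,\ |\mathbf k\cdot\zeta_{j,x}|\le G^i\}.$$
For some $i\le nd$ we have $\Lambda_{j,i}=\Lambda_{j,i+1}$ for all $j$. Refining $X$, we take $i$ independent of $x$. Split $\mathbf c_{j,x}=\mathbf c^\parallel_{j,x}+\mathbf c^\perp_{j,x}$ orthogonally, with $\mathbf c^\parallel_{j,x}\in\Lambda_{j,i}$. Put $\vartheta_x=\max_j|\mathbf c^\perp_{j,x}|$.

For a generator $\mathbf k$ of $\Lambda_{j,i}$, the number
\begin{equation}\label{int}
\mathbf k\cdot\zeta_{j,x}z-\mathbf k\cdot\{\zeta_{j,x}z\}
\end{equation}
is an integer of size $O(G^i+dH_i)$. Using a basis of generators, we see that $\mathbf c^\parallel_{j,x}\cdot\{\zeta_{j,x}z\}$ always equals one of $\Delta^\#$ affine functions. So we are done if $\vartheta_x\le\ep G$ on half of $X$. Otherwise we may assume $\vartheta_x>\ep G$ on all of $X$.

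We claim that then, for every $x\in X$ and every $x'\in X$ outside a set of measure $1/M$,
\begin{equation}\label{overlap}
\vartheta_{x'}\le\vartheta_x\quad\Longrightarrow\quad|Y_x\cap Y_{x'}|\le C^{d'}/M.
\end{equation}
By symmetry this gives $\iint|Y_x\cap Y_{x'}|\,dx\,dx'\lesssim C^{d'}/M$. For $M$ large, that contradicts the lower bound $1/\Delta^\#$ given by Cauchy--Schwarz. It remains to prove \eqref{overlap}.

\step{Step II: Confinement to thin slabs.} Put $\vartheta=\vartheta_x$. Let $Z(y)\in[0,1)^{d'}$ collect the vectors $\{\zeta_{j,x}(x_j+\theta_j(y-x))\}$ and the same vectors for $x'$. Divide $[0,1)^{d'}$ into cubes $\square$ of side $\rho=1/(MH_i)$, with centers $Z_\square$. Divide the $y$-axis into \emph{long} intervals of length $1/(MG^i)$, and each of these into $G^{1/2}$ equal \emph{short} intervals.

While $y$ stays in a long interval and $Z(y)$ stays in a cube, the integers \eqref{int} vary by less than one. They are therefore constant. Subtract the relations \eqref{Prel} for $x$ and $x'$. For such $y\in Y_x\cap Y_{x'}$ we obtain
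$$v(y)\cdot(Z(y)-Z_\square)\approx S(y).$$
Here $v(y)$ has the blocks $\theta_j'(y-x)\mathbf c^\perp_{j,x}$ and $-\theta_j'(y-x')\mathbf c^\perp_{j,x'}$, so $|v|+|v'|\lesssim\vartheta$. The function $S$ depends on the cube and the long interval. It is a combination of fixed powers of $|y-x|$ and $|y-x'|$. For $G$ large, the error in $\approx$ is at most $\rho\vartheta/M$.

The left side is $O(d'\rho\vartheta)$, so we may truncate $S$ at this height. By (F2), the truncation has total variation $O(d'\rho\vartheta)$. Hence it varies by more than $\rho\vartheta/M$ on only $O(d'M)$ short intervals. Discard those intervals, for all cubes and all long intervals. The total measure lost is $O(\rho^{-d'}d'MG^{-1/2})\le1/M$.

On each remaining short interval, $Z$ maps $Y_x\cap Y_{x'}$ into a set
$$\Sigma=\bigcup_\square\{Z\in\square:\ |v\cdot Z-s_\square|\le C\rho\vartheta/M\},$$
where $v$ is a value of $v(y)$ and the $s_\square$ are constants.

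Choose $j$ with $|\mathbf c^\perp_{j,x}|=\vartheta$. Let $e\in\R^{d'}$ be the unit vector $\mathbf c^\perp_{j,x}/\vartheta$, placed in the corresponding block. Then $|v\cdot e|\sim|v|\sim\vartheta$. Let $\Sigma^+$ be the $\rho/M$-neighborhood of $\Sigma$ in the torus. A segment of length $\rho$ comes near at most $4^{d'}$ cubes. So $\Sigma^+$ occupies a fraction at most $C^{d'}/M$ of any such segment parallel to $e$.

\step{Step III: Equidistribution across the slabs.} Convolve twice the indicator of the $\rho/(2M)$-neighborhood of $\Sigma$ with the product Fej\'er kernel of order $H_{i+1}$. Outside the ball of radius $\rho/(2M)$, this kernel has mass $O(d'^{\,3/2}M^{-2})$. We get a trigonometric polynomial $\chi$ with
$$\one_\Sigma\le\chi\le2\cdot\one_{\Sigma^+}+1/M,\qquad|\widehat\chi|\le2.$$
Its Fourier modes with $\mathbf k\cdot e=0$ add up to the mean of $\chi$ along a line parallel to $e$. Their sum is therefore at most $C^{d'}/M$ everywhere.

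Suppose $\mathbf k\cdot e\ne0$. Then the block $\mathbf k_{j,x}$ is not in $\Lambda_{j,i+1}$, so $|\mathbf k_{j,x}\cdot\zeta_{j,x}|>G^{i+1}$. The derivative of the phase of this mode is $u(y-x)-\tilde u(y-x')$, where $u,\tilde u\in\operatorname{span}\{\theta_2',\dots,\theta_n'\}$. Moreover $u$ is independent of $x'$, and $\sup|u|\gtrsim G^{i+1}$.

This span does not contain $1$. Apply Lemma \ref{Eu} with $\kappa=(3H_{nd+1})^{-d'}/M$. Unless $x'$ lies in a set of measure $\kappa$, the derivative is at least $c\kappa^CG^{i+1}$ in modulus outside a set of $y$ of measure $\kappa$. By (F2) and integration by parts, the absolute values of the integrals of the mode over all short intervals add up to
$$O(\kappa+MG^{-1/2}\kappa^{-C})=O(\kappa).$$
There are at most $1/(\kappa M)$ modes. Summing over them proves \eqref{overlap}.
\end{proof}

\subsection{Proof of Proposition \ref{sub}}
We use induction on $n$, and write $y_j=x_j+\g_j(t)$. We first find polynomials of bounded degree. Since we can repeat the argument on a dense subset, it suffices to do this for one prescribed index. At the outset, prune $E$ for the projection $(x_{<j},y_j)$ belonging to that index. If $n=1$, Steps I and II are omitted.

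\step{Step I: The fine variables.} For $h=(0,h_2,\dots,h_n)$, subtract \eqref{rel} at $(x,t)$ from \eqref{rel} at $(x+h,t)$. The term $j=1$ cancels. By Cauchy--Schwarz and the inductive hypothesis, on a dense set of $(x,h,t)$ with both points in $E$, the differences
$$\phi_j(x_{<j}+h_{<j};y_j+h_j)-\phi_j(x_{<j};y_j),\qquad j\ge2,$$
are $\approx$ polynomials in $y_j$ that depend on $x_{<j}$ and $h$.

For a dense set of values of $x_{<j}+h_{<j}$, we can fix $x_{<j}$ and $h_{j+1},\dots,h_n$ so that Lemma \ref{F} applies. Do this for $j=2,\dots,n$ in turn, pruning for $(x_{<j},y_j)$ before each turn. We reach a dense subset of $E$ on which each $\phi_j$, $j\ge2$, is $\approx$ a polynomial plus a bracket form in $y_j$. Both depend on $x_{<j}$.

\step{Step II: Removing the brackets.} Define $\theta_j$ by $\g_j=\theta_j\circ\g_1$. Its exponent is $\alpha_j/\alpha_1\notin\{0,1\}$. Divide \eqref{rel} by $\g_1'$. For a dense set of $(x_2,\dots,x_n)$, the result has the form \eqref{Prel} in the variables $x_1,y_1$. Apply Lemma \ref{P} and pigeonhole the affine functions. For a dense set of $x$, every $\phi_j$ with $j\ge2$ is then $\approx$ a polynomial in $y_j$ on a common dense set of $t$.

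\step{Step III: The coarse variable.} Fix suitable $x_2,\dots,x_n$. We now have $\phi_1(y)\approx\tilde u_{x_1}(y-x_1)$ on a dense set, with $\tilde u_{x_1}$ in a fixed power space. By Cauchy--Schwarz, some $x_1$ shares a dense set of $y$ with each member of a dense set of $x_1'$. By Lemma \ref{Eu}, $\tilde u_{x_1}$ is $\approx$ a polynomial.

Thus, for every $j$ and a dense set of $x_{<j}$, the function $\phi_j(x_{<j};\cdot)$ is $\approx$ a polynomial on a dense set of attained $y_j$. The initial pruning turns this into a dense subset of $E$, as required.

\step{Step IV: Degrees and coefficients.} Insert the polynomials $q_j$ into \eqref{rel}. By (F1), for a dense set of $x$ the relation holds for the coefficient of each power of $t$. The $j$-th term contributes a nonzero constant times $q_j^{(d-1)}(x_{<j};x_j)$ to the coefficient of $t^{d\alpha_j-1}$.

Treat the indices in increasing order of $|(D_j+1)\alpha_j|$, and consider the power $t^{(D_j+1)\alpha_j-1}$. It does not occur in $u_x$. Suppose $d\alpha_i=(D_j+1)\alpha_j$ with $i\ne j$. Coherence forces $d>D_i+1$. So $i$ has already been treated, and it contributes nothing. Hence $q_j^{(D_j)}(x_{<j};x_j)\approx0$. After pruning, (F1) gives $q_j^{(D_j)}\approx0$ coefficientwise, and we delete the terms of degree at least $D_j$.

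The same argument, with $W=\{0\}$, $D_j=0$ and $\ep=1$, bounds the coefficients by $\Delta^\#$. \qed

\section{Treatment of a single scale: smoothing}\label{SS}

In this section $n\ge1$, $R$ is large, and $\ell_1,\dots,\ell_n>0$ satisfy $\ell_j\ge R\ell_{j+1}$. For the induction we allow curves with $\|\tilde\g_j-\g_j\|_{C^2[1,2]}\le1/R$. For $|f_j|\lesssim1$ put
$$y_j=x+\ell_j\tilde\g_j(t),\qquad\Phi_x(t)=\one_{[1,2]}(t)\prod_jf_j(y_j),\qquad T[w]\vec f(x)=\int\Phi_xw.$$
After rescaling, each of the halves $t>0$ and $t<0$ of $T_k^P$ has this form. For bounded $\Phi$ we have
\begin{equation}\label{local}
\Big|\int\Phi w\Big|\lesssim\cA_\tau(\Phi)+\tau\|w\|_{BV},\qquad\text{where}\quad\cA_\tau(\Phi):=\int_\R\Big|\fint_0^\tau\Phi(t+u)\,du\Big|\,dt.
\end{equation}

Let $\bar\ell_j$ be the power of two in $[\ell_j,2\ell_j)$, and let $I$ be a dyadic interval of length $\bar\ell_1$. Put $\chi_I=(1+\dist(\cdot,I)/|I|)^{-2}$. The operator $S_l$ acts on the $j$-th function by the multiplier $\varphi(2^{-l}\ell_j\xi)$. Here $\varphi$ is smooth and $\one_{[-1,1]}\le\varphi\le\one_{[-2,2]}$.

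\begin{thm}\label{smooth}
If $R,2^l\ge K$, then
$$\fint_I\ \sup_{\|w\|_{BV}\le2^l/K}\big|T[w]\vec f-T[w]S_l\vec f\,\big|\le\omega(K).$$
\end{thm}

\begin{lem}\label{freq}
Let $K\ge\Delta^\#$ and $R,\lambda\ge K^\#$. Suppose $|f_j|\le1$ and $|f_j'|\le\lambda/\ell_j$ for all $j$.
\begin{enumerate}
\item[(a)] If some $f_j$ equals $\ell_j\lambda^{-1}g'$ with $|g|\le1$, then $\fint_I\cA_{K/\lambda}(\Phi_x)\,dx\le1/\Delta$.
\item[(b)] Let $\tilde\g_j=\g_j$. Suppose that $X\subset I$, that $P_x\in W$ with $\|P_x\|_0\le\lambda$, and that
$$\int_X\cA_{K/\lambda}(e^{iP_x}\Phi_x)\,dx\ge|I|/\Delta.$$
Then there are $X'\subset X$ with $|X'|\ge|I|/\Delta^\#$, and polynomials $Q_j$ of degree at most $D_j$, such that
$$\Big\|P_x+\sum_j\big(Q_j(x+\ell_j\g_j(\cdot))-Q_j(x)\big)\Big\|_0\le\lambda K^{-1/3}\qquad(x\in X').$$
Each $Q_j$ depends only on the dyadic interval of length $\bar\ell_j$ containing $x$.
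\end{enumerate}
\end{lem}

We prove the two results together. Theorem \ref{smooth} for $n-1$ functions gives (a) for $n$ functions. Part (a) for at most $n$ functions gives Theorem \ref{smooth} for $n$ functions. That in turn gives (b).

\subsection{Local frequencies: proof of Lemma \ref{freq}}
If (a) fails, the lower bound in (b) holds with $X=I$ and $P_x=0$. So both parts can start from this bound.

\step{Step I: Differencing.} Let $\mu_K$ be the probability measure with density $K^{-1}(1-|u|/K)_+$. Put
$$G_j(y,v)=f_j(y+\ell_jv/\lambda)\overline{f_j(y)}.$$
This is $1$-Lipschitz in $v$. Cauchy--Schwarz and Taylor's formula give
\begin{equation}\label{vdc}
\Delta^{-2}\lesssim\frac1{|I|}\Big|\int_X\int_1^2\int e^{iuP_x'(t)/\lambda}\prod_jG_j(y_j,u\g_j'(t))\,d\mu_K(u)\,dt\,dx\Big|+\frac1K.
\end{equation}

\step{Step II: Averaging the factors separately.} Choose $2^l=K^\#\ge K^3$ so that Theorem \ref{smooth} gives the bound $K^{-3}$ when $w$ is the indicator of an interval. Put $\eta=2^{-2l}$. We may assume $R,\lambda\ge\eta^{-2}$. Let $\bar G_j(\cdot,v)$ be the average of $G_j(\cdot,v)$ over the intervals of a grid of mesh $\eta\ell_j$. Then $S_l\bar G_j=S_lG_j+O(2^{-l})$.

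We claim that all $G_j$ in \eqref{vdc} can be replaced by $\bar G_j$. Fix $u$ and cut $[1,2]$ into intervals of length $K^{-2}$. On each one, freeze $u\g_j'(t)$ and $uP_x'(t)/\lambda$. The total error is $O(1/K)$. It now suffices to make the replacement on each interval with error $O(K^{-3})$.

In case (b), this follows from Theorem \ref{smooth} for $n$ functions.

In case (a) with $n=1$, it follows by integrating in $x$. If $n\ge2$, substitute $x\mapsto x-\ell_n\tilde\g_n(t)$, at a cost $O(1/R)$. The last factor becomes $G_n(x)$, and the other curves change by $O(1/R)$. By Theorem \ref{smooth} for $n-1$ functions, we may apply $S_l$ to the other factors, with or without bars. Their $t$-integral is then Lipschitz in $x$ with constant $O(2^l/\ell_{n-1})$. So $G_n$ can also be replaced by $\bar G_n$. This proves the claim.

\step{Step III: Random frequencies.} Let $\Omega$ be an interval of the $j$-th grid. Plancherel's theorem for $f_j\one_\Omega$ gives a positive measure $\nu_{j,\Omega}$, of mass at most one, such that
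$$\bar G_j(y,v)=\int e^{iv\xi}\,d\nu_{j,\Omega}(\xi)+O(1/K)\qquad(y\in\Omega,\ |v|\lesssim K).$$
Independently for all $j$ and $\Omega$, sample a frequency from $\nu_{j,\Omega}$. With the remaining probability, leave it undefined. This gives partially defined step functions $\phi_j$. Since $0\le\widehat{\mu_K}(\theta)\lesssim(1+K|\theta|)^{-2}$, \eqref{vdc} shows that the set of $(x,t)\in X\times[1,2]$ with
\begin{equation}\label{freqrel}
\Big|\lambda^{-1}P_x'(t)+\sum_j\g_j'(t)\phi_j(y_j)\Big|\le K^{-1/2}
\end{equation}
has expected measure $\gtrsim\Delta^{-2}|I|$.

In case (a), for the distinguished $j$ and $M\le K$, integration by parts gives $\int G_j(y,v)\,d\mu_M(v)=O(1/M)$. Hence $\nu_{j,\Omega}([-1/M,1/M])\lesssim1/M$. So in this case we may also require $|\phi_j(y_j)|\ge c\Delta^{-2}$. Fix a sample for which the set has measure $\gtrsim\Delta^{-2}|I|$.

\step{Step IV: Separating the scales.} Parametrize $I$ by
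$$x=\inf I+\sum_{j<n}\bar\ell_{j+1}\lfloor\ell_jx_j/\bar\ell_{j+1}\rfloor+\ell_nx_n,\qquad0\le x_j<\bar\ell_j/\ell_j.$$
This map preserves normalized measure. Let $z_j$ be the left endpoint of the dyadic interval of length $\bar\ell_j$ containing $x$. It depends only on $x_{<j}$, and
$$y_j=z_j+\ell_j\big(x_j+\g_j(t)+O(1/R)\big).$$
Dropping the error changes $\phi_j(y_j)$ only on a set of measure $O(1/(\eta R))$. So Proposition \ref{sub} applies to the functions $\phi_j(z_j+\ell_j\,\cdot)$, with $\ep=K^{-1/2}$.

In case (a) we use $W=\{0\}$ and get $c\Delta^{-2}\le K^{-1/2}\Delta^\#$. This is a contradiction.

In case (b), fix the fractional parts of $\ell_jx_j/\bar\ell_{j+1}$, $j<n$, so that the set of $(x,t)$ remains dense. Then $q_j$ depends only on $z_j$. Define $Q_j$ by $\ell_jQ_j'(z_j+\ell_jy)=\lambda q_j(y)$. For a dense set of $x$, \eqref{freqrel} and (F1) bound the derivative of the phase in (b) by $\lambda K^{-1/2}\Delta^\#$ on all of $[1,2]$. Since $W$ contains no nonzero constants, (b) follows. \qed

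\subsection{Summation over the frequencies}
The gain in Lemma \ref{freq} does not improve as $\lambda\to\infty$, so we need orthogonality. Let $K=2^\kappa$. Define $\widetilde S_l$ by $(S_l-S_{l-1})f_j=2^{-l}\ell_j(\widetilde S_lf_j)'$. With $S$ equal to $S_l$ or $S_{l-1}$, call
$$\widetilde S_lf_j,\qquad2^{-l}\ell_j(Sf_j)',\qquad(S-S_{l-2\kappa})f_j$$
the \emph{band pieces} at level $l$. By Plancherel's theorem, their squared $L^2$ norms add up to $O(\kappa\|f_j\|_2^2)$ as $2^l/\ell_j$ runs over a geometric sequence. The standard local form of this estimate also holds. For bounded $f_j$, the squared $L^2(\chi_I)$ norms add up to $O(\kappa^2|I|)$ over $l\ge3\kappa$.

\begin{lem}\label{el}
If $R,2^l\ge K^\#$, there is a function $e_{l,K}\ge0$ such that, for every weight $w$,
$$\big|T[w]S_l\vec f-T[w]S_{l-1}\vec f\,\big|\le e_{l,K}+CK2^{-l}\|w\|_{BV},\qquad\int_Ie_{l,K}\le\omega(K)\sum_h\|h\|^2_{L^2(\chi_I)}.$$
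The sum is over the band pieces at level $l$ of $f_1,\dots,f_n$.
\end{lem}

\begin{proof}
Telescope the difference. Each term contains a factor
$$(S_l-S_{l-1})f_j(y_j)=2^{-l}\tilde\g_j'(t)^{-1}\tfrac d{dt}\widetilde S_lf_j(y_j).$$
Integrate by parts. If the derivative falls on $w/\tilde\g_j'$, the result is $O(2^{-l}\|w\|_{BV})$. Otherwise it creates a second band piece. In that case, split each remaining factor into $S_{l-2\kappa}f_i$ and a band piece.

In each resulting product, let $i$ be the first index that carries a band piece $h_i$, and let $h_{i'}$ be another band piece. The factors before $i$ are Lipschitz in $t$ with constant $O(2^l/K^2)$. Let $\Phi_x'$ be the product of the factors from $i$ on. By \eqref{local}, the term is at most a constant times
$$\cA_{K2^{-l}}(\Phi_x')+K^{-1}\int|\Phi_x'|+K2^{-l}\|w\|_{BV}.$$
We let $e_{l,K}$ collect the first two expressions over all terms.

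Let $I'\subset I$ be dyadic, of length $\bar\ell_i$. Insert slightly wider smooth frequency projections in front of $h_i$ and $h_{i'}$, using an annular one for $\widetilde S_lf_j$. Regard $\fint_0^{K2^{-l}}\Phi_x'(t+u)\,du$ as a bilinear map of $(h_i,h_{i'})$ into $L^1(I'\times\R)$.

On $L^\infty\times L^\infty$ its norm is at most $\omega(K)|I'|$. This follows from Lemma \ref{freq}(a), since $\widetilde S_lf_j$ is one of the factors. On $L^1(\chi_{I'})\times L^1(\chi_{I'})$ its norm is $O(1/|I'|)$, since $(x,t)\mapsto(y_i,y_{i'})$ is injective with Jacobian $\sim\ell_i$. Interpolation gives the norm $\omega(K)$ on $L^2(\chi_{I'})\times L^2(\chi_{I'})$.

The second expression obeys the same bound by Cauchy--Schwarz. Finally, $\sum_{I'}\chi_{I'}\lesssim\chi_I$.
\end{proof}

For large $X$, let $X^\flat\le X^{1/3}$ be the largest value of $K$ that Lemma \ref{el} allows when $R,2^l\ge X$. Then $\omega(X^\flat)$ has the form $\omega(X)$.

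\begin{proof}[Proof of Theorem \ref{smooth}]
By dominated convergence, $T[w]S_{l'}\vec f\to T[w]\vec f$ as $l'\to\infty$. Sum Lemma \ref{el} over $l'>l$, with the parameter $K^\flat$. The remainders total $O(K^{-1/2})$. The integrals of the $e_{l',K^\flat}$ over $I$ total at most $\omega(K)|I|$.
\end{proof}

We also need a version for many scales. A \emph{line} is a finite set $\Pi$ of pairs $(k,l)$ on which one of the two coordinates is constant. Write $T_k[w]$ for $T[w]$ with $\ell_j=\ell_{j,k}$ and $\tilde\g_j=\g_j$.

\begin{cor}\label{removal}
Let $|g_j|\le\one_F$, and let $R_k,2^l\ge K$ on a line $\Pi$. Outside a set of measure $\omega(K)|F|$,
$$\big|T_k[w]\vec g-T_k[w]S_l\vec g\,\big|\le\omega(K)\qquad\text{whenever }(k,l)\in\Pi\text{ and }\|w\|_{BV}\le2^l/K.$$
\end{cor}

\begin{proof}
If $k$ is constant, the single function $\sum_{2^{l'}>K}e_{l',K^\flat}$ serves for all $l$. Its integral is at most $\omega(K)|F|$.

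If $l$ is constant, apply Lemma \ref{el} at scale $k$ and level $l+d$, $d\ge1$, with the parameter $\min(2^dK,R_k)^\flat$. For each $k$ the remainders total $O(K^{-1/2})$. Where the minimum is $2^dK$, sum the integrals first in $k$. Elsewhere, sum them first in $d$. The total is at most
$$\Big(\sum_d\omega(2^dK)+\sum_{R_k\ge K}\omega(R_k)\Big)|F|\le\omega(K)|F|.$$
In both cases Chebyshev's inequality finishes the proof.
\end{proof}

\section{Treatment of the resonances: a multi-scale inverse theorem}\label{INV}

\subsection{Selection of rows}

\begin{lem}\label{select}
Fix $j$, a line $\Pi$, $\delta>0$ and an integer $N\ge2$. There are $N$ functions, called \emph{rows}, that are bounded in modulus by $|f_j|$ and have the following property for $x$ outside a set of measure $C\delta^{-2}N^{-1}|F|$.

Let $(k,l)\in\Pi$, and let $Q$, of degree at most $D_j$, be $(\delta,l)$-heavy for $f_j$ on $I=I_{j,k}(x)$. Then some row equals $f_je^{-i\widetilde Q}$ on $I^*$, where $\deg\widetilde Q\le D_j$ and $\|Q-\widetilde Q\|_I\le N^C2^l$.
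\end{lem}

\begin{proof}
Since $\Pi$ is a line, the finitely many relevant pairs $(I,l)$ can be ordered so that both $|I|$ and $2^{-l}|I|$ are nonincreasing. Go through them in this order. At $(I,l)$, keep selecting pairs $(I,Q)$ with $Q$ heavy, as long as both of the following can be met:
\begin{enumerate}
\item $\|Q-\widetilde Q\|_I>N^C2^l$ for every earlier $(\widetilde I,\widetilde Q)$ with $\widetilde I^*\cap I^*\ne\emptyset$;
\item fewer than $N$ earlier pairs have $3\widetilde I^*\cap3I^*\ne\emptyset$.
\end{enumerate}
By (2), greedy coloring splits the selected pairs into $N$ classes, in each of which the intervals $3I^*$ are disjoint. Each class defines a row $\sum\one_{3I^*}f_je^{-iQ}$.

If the asserted property fails at $(I,l)$, then the selection there was stopped by (2). In that case $I\subset\{\sum\one_{9\widetilde I^*}\ge N\}$. So it suffices to prove $\Sigma\lesssim\delta^{-2}|F|$, where $\Sigma$ is the sum of $|I|$ over the selected pairs.

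For each selected pair there is a function $h=e^{iQ}\psi$ with $\langle f_j,h\rangle\ge\delta|I|$. Here $|\psi|\le\one_{I^*}$, and $\psi$ is constant on dyadic intervals of length $2^{-l}|I|$. By the ordering, the step functions of earlier pairs are also constant on these intervals. For $C$ large, (1) and (F3) give $|\langle h,\tilde h\rangle|\lesssim|I|/N$ for each earlier $\tilde h$. By (2), fewer than $N$ of these inner products are nonzero. Hence $\|\sum h\|_2^2\lesssim\Sigma$, and so $\delta\Sigma\lesssim|F|^{1/2}\Sigma^{1/2}$.
\end{proof}

\subsection{One step of descent}

\begin{lem}\label{descent}
There is $c_*>0$ with the following property. Let $A\ge1$, let $L$ be large in terms of $A$, and let $k,l\ge L$ on a line $\Pi$. Let $\delta\ge L^{-A}$ and $|g_j|\le\one_F$. For $x$ outside a set of measure $\omega(2^L)|F|$, whenever
$$(k,l)\in\Pi,\qquad P\in W,\qquad\|P\|_k\le L^A2^l,\qquad|T_k^P\vec g(x)|>\delta,$$
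there is $\vec Q$ such that $\|P+\vec Q_x\|_k\le2^{l-1}$ and each $Q_j$ is $(c_*\delta,l-1)$-heavy for $g_j$ on $I_{j,k}(x)$.
\end{lem}

\begin{proof}
One of the two halves of $T_k^P\vec g(x)$ exceeds $\delta/2$. We treat $t>0$. The other case is identical, because $t\mapsto-t$ preserves $W$ and $\|\cdot\|_k$. We identify $P$ with its rescaling $P(2^k\cdot)$.

Let $K$ be the largest power of $2^{20}$ with $K^\#\le\min(R_L,2^L)$. Then $K$ and $1/\omega(K)$ exceed any fixed power of $L$. Put $\lambda=2^lK^{1/20}$, and write $S^{(\mu)}$ for $S_{\log_2\mu}$. By Corollary \ref{removal}, outside an acceptable set we may replace $\vec g$ by $S^{(\lambda)}\vec g$ and keep the lower bound $\delta/3$.

\step{Step I: Active intervals.} For $(k,l)\in\Pi$, call an interval $I$ of generation $s_j(k)$ \emph{active} if
$$\fint_{I^*}\big|(S^{(\lambda)}-S^{(\lambda/K^2)})g_j\big|>c\delta.$$
By Plancherel's theorem, the total length of the active intervals, summed over $j$ and $\Pi$, is $O(\delta^{-2}|F|\log K)$.

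Let $j_0$ be the first index for which $I_{j_0,k}(x)$ is active. Put $j_0=n+1$ if there is none. For $j<j_0$, replace the $j$-th function by $S^{(\lambda/K^2)}g_j$, and set $Q_j=0$. Absorb these factors and the kernel into a weight $w_x$. If $c$ is small, then
\begin{equation}\label{wx}
\|w_x\|_{BV}\lesssim\lambda/K^2,\qquad\big|T_k[w_xe^{iP}](S^{(\lambda)}g_j)_{j\ge j_0}(x)\big|>\delta/4.
\end{equation}

We use the following criterion for heaviness. Let $|h|\le1$ and $K\le\mu\le2^lK^{-1/5}$. Then $S^{(\mu)}h=S^{(\mu)}\E_{s_j(k)+l-1}h+O(K^{-1/5})$. At the point $y_j$, the values outside $I_{j,k}(x)^*$ contribute $O(1/K)$. Hence
\begin{equation}\label{crit}
\int_1^2|S^{(\mu)}h(y_j)|\,dt\gtrsim\delta\quad\Longrightarrow\quad\fint_{I_{j,k}(x)^*}|\E_{s_j(k)+l-1}h|\gtrsim\delta.
\end{equation}
By \eqref{wx}, this shows that $Q_j=0$ is heavy for $j<j_0$. If $j_0=n+1$, then (F3) gives $\|P\|_k\lesssim\delta^{-C}\lambda/K^2$, and we are done.

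\step{Step II: The estimate on an active interval.} Fix $(k,l)$, an index $j_0$, and an active interval $I$ of generation $s_{j_0}(k)$. Let $X\subset I$ be the set of points with this $j_0$ at which \eqref{wx} holds, but the conclusion fails, for some $P=P_x$. By Step I, it suffices to prove $|X|\le\omega(K)|I|$.

Put $\Delta=\exp((\log K)^{c'})$ with $c'$ small, and suppose $|X|>\Delta^{-1/2}|I|$. By \eqref{local} and \eqref{wx}, Lemma \ref{freq}(b) applies to constant multiples of $S^{(\lambda)}g_j$, $j\ge j_0$. It gives a set $X'$ and polynomials $Q_j$ with $\|P_x+\vec Q_x\|_k\le\lambda K^{-1/3}\le2^{l-1}$ on $X'$.

At the cost of a constant factor in $|X'|$, we may assume for each $j$ that the intervals $I_{j,k}(x)^*$, $x\in X'$, are equal or disjoint. Put $h_j=g_je^{-iQ_j}$ on these intervals, and $h_j=0$ elsewhere.

Apply Theorem \ref{smooth} on $I$ to remove $S^{(\lambda)}$ from \eqref{wx}. Demodulate as in \eqref{demod}. Then apply Theorem \ref{smooth} again, now to $(h_j)$, at the frequency $\lambda K^{-1/4}$. Both errors have mean at most $\omega(K)$ on $I$. If $c'$ is small, this is much less than $\delta|X'|/|I|$. So for some $x\in X'$,
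$$\big|T_k[w_xe^{i(P_x+\vec Q_x)}](S^{(\lambda K^{-1/4})}h_j)_{j\ge j_0}(x)\big|>\delta/5.$$
By \eqref{crit}, the $Q_j$ with $j\ge j_0$ are heavy as well. This contradicts $x\in X$.
\end{proof}

\subsection{The inverse theorem}
Fix an integer $C_1\ge2$ with $c_0C_1\ge10$. Let $A\ge2$ be an integer, and let $L_0$ be large in terms of $A$. For $L\ge L_0$ put
$$\delta_L=L^{-A},\qquad N_L=L^{3A},\qquad\Pi_L=\{(k,L):k\ge C_1L\}.$$
Here $k$ ranges over our finite set of scales. The \emph{rows of level $L$} are those given by Lemma \ref{select} for $\Pi_L$, $c_*\delta_L$ and $N_L$. The exceptional sets of all levels have total measure $O(L_0^{1-A}|F|)$. We discard them.

\begin{thm}\label{inverse}
The following holds for $x$ outside a set of measure $C_AL_0^{1-A}|F|$. Suppose $L\ge L_0$, $k\ge C_1L$ and $|T_k^P\vec f(x)|>\delta_L$. Then there is $\vec Q$ such that $\|P+\vec Q_x\|_k\le2^L$ and each $Q_j$ is $(c_*\delta_L,L)$-heavy for $f_j$ on $I_{j,k}(x)$.
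\end{thm}

\begin{proof}
The proof iterates one operation. Suppose that $\|P+\vec Q_x\|_k\le2^l$, where the $Q_j$ are heavy at level $l$. By Lemma \ref{select}, we can replace them by polynomials $\widetilde Q_j$ belonging to rows $g_j$. The norm of the phase is then $O(N^C2^l)$. By \eqref{demod}, passing to $\vec g$ does not change the modulus of the integral. Apply Lemma \ref{descent} to $\vec g$, with $CA$ in place of $A$, and add the polynomials it gives to the $\widetilde Q_j$. The result is a heavy tuple at level $l-1$, with phase of norm at most $2^{l-1}$. Using this operation everywhere on one line costs the exceptional sets of Lemma \ref{select}, and those of Lemma \ref{descent} for $N^n$ tuples of rows.

First fix $k$ and let $L=\lfloor k/C_1\rfloor$. Choose $l_{\max}>L$ with $\|P\|_k\le2^{l_{\max}}$ for all our finitely many phases. Use the line $\{(k,l):L<l\le l_{\max}\}$, with $\delta=\delta_L$, and with rows selected for $c_*\delta_L$ and $N_L$. Lemma \ref{descent} applied to $\vec f$ itself starts the descent. The operation then takes us down to level $L$. The exceptional set has measure at most
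$$C\big(\delta_L^{-2}N_L^{-1}+N_L^n\,\omega(2^L)\big)|F|\lesssim_AL^{-A}|F|.$$
Each $L$ arises from $C_1$ values of $k$. This proves the theorem for the largest admissible $L$ at each scale.

The other cases follow by downward induction on $L$. If $k\ge C_1(L+1)$ and $|T_k^P\vec f(x)|>\delta_L$, the conclusion holds at level $L+1$. Perform the operation once, on the line $\Pi_{L+1}$, with the rows of level $L+1$ and with $\delta=\delta_L$. This costs $N_{L+1}^n\omega(2^L)|F|$ for all $k$ together.
\end{proof}

\section{Treatment of a single tree}\label{TR}

In this section $m$ is a large integer, and $J$ denotes an interval of scales in $[C_1m,\infty)$.

\begin{prop}\label{tree}
Let $\delta,\sigma_1,\dots,\sigma_n\ge2^{-m}$, with $\delta\le1$. There is a set $\Omega$ with $|\Omega|\lesssim m\sum_{\sigma_j<1}|F_j|/\sigma_j$, and for every $\vec g$ with $|g_j|\le|f_j|$ there is a set $\Omega(\vec g)$ of measure at most $\omega(2^m)|F|$, such that the following hold for all $J$.
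\begin{enumerate}
\item[(a)] If $x\notin\Omega\cup\Omega(\vec g)$, then
$$\Big|\sum_{k\in J}T_k^0\vec g(x)\Big|+\max_{k\in J}\cM_k\vec f(x)\lesssim m^{4n}\prod_j\sigma_j+\omega(2^m).$$
\item[(b)] Let $x\notin\Omega(\vec g)$. Suppose that, for one $j$, the zero polynomial is $(\delta,4m)$-light for $g_j$ on $I_{j,k}(x)$ whenever $\dist(k,J)\le Cm$. Then
$$\Big|\sum_{k\in J}T_k^0\vec g(x)\Big|\lesssim m^{3n}\delta^{1/2}+\omega(2^m).$$
\end{enumerate}
\end{prop}

\subsection{A martingale model}
Write $s=s_j(k)$ and $\tau h=h(\cdot+\g_j(t))$. Define
$$\sA_{j,k}=\E_{s-m}g_j,\qquad b_{j,k}=(\E_{s+m}-\E_{s-m})g_j,\qquad\sB_{j,k}=(\E_{s+2m}-\E_{s-2m})\tau b_{j,k},$$
and
$$U_k^m=\int\prod_j(\sA_{j,k}+\sB_{j,k})\,\cK_k(t)\,dt.$$
We have $\sum_k\|b_{j,k}\|_2^2\lesssim m|F|$. Since $k\ge C_1m$, the factors with index less than $j$ are constant on the intervals of generation $s_j(k)-2m$.

\begin{lem}\label{model}
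Outside a set of measure $\omega(2^m)|F|$ we have $|\sum_{k\in J}(T_k^0\vec g-U_k^m)|\le\omega(2^m)$ for all $J$. The same holds with $\cK_k$ replaced by $\cK_k^+=2^{-k}\one_{2^k\le|t|<2^{k+1}}$.
\end{lem}

We first prove two martingale estimates. Fix $j$, and write $g=g_j$, $s_k=s_j(k)$ and $\sA_k=\sA_{j,k}$. A \emph{$k$-atom} is an interval of generation $s_k-2m$. Let $2^{-m}\le a\le a^*$. An atom is \emph{small} if, for $I'$ equal to the atom or either of its neighbors,
$$\Big|\fint_{I'}g\Big|\le a\qquad\text{and}\qquad\fint_{I'}|g|\le a^*.$$

\begin{lem}\label{M}
Let $b_k=(\E_{r_k'}-\E_{r_k})g$, where $|r_k-s_k|,|r_k'-s_k|\le2m$. Let $\pi_{k,x}$ be complex measures of total variation at most $w$, supported in $|v|\le2^{2m-s_k}$ and depending only on the $k$-atom of $x$. Put
$$\tilde c_k(x)=\int b_k(x+v)\,d\pi_{k,x}(v),\qquad c_k=(\E_{s_k+2m}-\E_{s_k-2m})\tilde c_k.$$
The following holds for $x$ outside a set of measure $2^{-m}w^{-2}\sum_k\|\tilde c_k\|_2^2$. Suppose that, for each $k\in J$, the $k$-atom of $x$ is small and $\E_r|\tilde c_k|(x)\le wa$ for $|r-s_k|\le2m$. Then
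$$\Big|\sum_{k\in J}c_k(x)\Big|\lesssim m^3w\sqrt{aa^*}.$$
\end{lem}

\begin{proof}
The function $\Psi(z)=\sqrt{1+|z|^2}-1\sim\min(|z|,|z|^2)$ is convex on $\mathbb C$, and
\begin{equation}\label{breg}
\Psi(z+h)-\Psi(z)-\nabla\Psi(z)\cdot h\gtrsim\Psi(h)\qquad(|z|\le1).
\end{equation}
For a small $k$-atom $I$, this and Jensen's inequality give
$$\int_{3I}\Psi(b_k/a)\lesssim\int_{3I}\big(\Psi(\E_{s_k+2m}g/a)-\Psi(\E_{s_k-2m}g/a)\big).$$
The integrand on the right has nonnegative integral over every $k$-atom. So we may telescope inside each maximal small atom $I_1$ contained in a given dyadic interval $I_0$. This yields
\begin{equation}\label{carl}
\sum_k\ \sum_{\text{small $k$-atoms }I\subset I_0}\int_{3I}\Psi(b_k/a)\lesssim m\sum_{I_1}\int_{3I_1}\Psi(g/a)\lesssim m\,\frac{a^*}a\,|I_0|.
\end{equation}

Let $\varepsilon_{k,r}$ be the indicator that the $k$-atom is small and $\E_{r-1}|\tilde c_k|\le wa$. It is measurable at generation $r-1$. Consider the dyadic martingale
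$$Z=\sum_k\ \sum_{s_k-2m<r\le s_k+2m}\varepsilon_{k,r}(\E_r-\E_{r-1})\tilde c_k.$$
Every summand is at most $wa$ in modulus, and each $r$ occurs for $O(m)$ values of $k$. On a $k$-atom $I$, \eqref{breg} and Jensen's inequality give
$$\sum_r\int_I\varepsilon_{k,r}|(\E_r-\E_{r-1})\tilde c_k|^2\lesssim(wa)^2\int_I\Psi\Big(\frac{\tilde c_k}{wa}\Big)\le(wa)^2\int_{3I}\Psi(b_k/a).$$

To estimate the oscillation of $Z$ on $I_0$, use \eqref{carl} for the atoms contained in $I_0$. Only $O(m^2)$ other summands are nonconstant on $I_0$. It follows that $Z$ has dyadic BMO norm $O(\beta)$, where $\beta=m^{3/2}w\sqrt{aa^*}$. Also $\|Z\|_2^2\lesssim m\sum_k\|\tilde c_k\|_2^2$. By the John--Nirenberg and Doob inequalities, the maximal function $Z^*$ satisfies
$$|\{Z^*>Cm\beta\}|\le2^{-4m}|\{Z^*>\beta\}|\le2^{-m}w^{-2}\sum_k\|\tilde c_k\|_2^2.$$
Under the hypotheses, $\sum_{k\in J}c_k(x)$ differs from an increment of $Z$ by $O(m^2)$ summands. The lemma follows.
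\end{proof}

\begin{lem}\label{abel}
Let $u_k$ be constant on $k$-atoms, and let $\kappa>0$. The following holds for $x$ outside a set of measure $C2^{-m}|F|$. Suppose $|\sum_{k\in J'}u_k(x)|\le\kappa$ for all intervals $J'\subset J$. Suppose also that, for each $k\in J$, the $k$-atom of $x$ is small and
\begin{equation}\label{abelh}
\E_r|\E_{s_k+m}g|(x)\le a\qquad(s_k-2m\le r\le s_k).
\end{equation}
Then $|\sum_{k\in J}\sA_ku_k(x)|\lesssim m^3\kappa\sqrt{aa^*}$. The same holds with $\E_{s_k-m+1}g$ in place of $\sA_k$.
\end{lem}

\begin{proof}
Order the scales so that $s_k$ is nondecreasing. Let $k^+$ be the successor of $k$, and let $Y_k$ be the sum of the $u_{k'}$ up to $k$. Then $Y_k$ is constant on $k$-atoms. For $y\in\kappa(\Z+i\Z)$, apply Lemma \ref{M}, with $2\kappa,2a,2a^*$ in place of $w,a,a^*$, to
$$\tilde c_k=c_k=(Y_k-y)\one_{|Y_k-y|\le2\kappa}\,(\sA_{k^+}-\sA_k).$$
At each point and scale, only $O(1)$ values of $y$ contribute. So the exceptional sets have total measure $O(2^{-m}|F|)$.

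Given $x$ and $J$, choose $y$ within $\kappa$ of the partial sum just before $J$. Summation by parts gives $\sum_J\sA_ku_k=-\sum_Jc_k+O(\kappa a)$. The hypothesis of Lemma \ref{M} on $\E_r|\tilde c_k|$ follows from \eqref{abelh}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{model}]
\step{Step I: Two single-scale estimates.} Let $S$ be a set of at least two indices, let $i=\min S$, and let $i'\in S\setminus\{i\}$. Suppose $|h_j|\lesssim1$ for $j\in S$, and $\E_{s_j(k)+m-1}h_j=0$ for one $j\in S$. Then
\begin{equation}\label{two}
\Big\|\int\prod_{j\in S}h_j(\cdot+\g_j(t))\,\cK_k(t)\,dt\Big\|_1\le\omega(2^m)\|h_i\|_2\|h_{i'}\|_2.
\end{equation}
Indeed, $S_{\lfloor m/2\rfloor}h_j=O(2^{-m/2})$ for that $j$. So Theorem \ref{smooth} gives the local bound for bounded inputs. Insert the projection $1-\E_{s_j(k)+m-1}$ and interpolate as in Lemma \ref{el}.

Next, with $s=s_j(k)$ and $b=b_{j,k}$, we have
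\begin{equation}\label{shift}
\|\sB_{j,k}-\tau b\|_2\lesssim2^{-m/2}\|b\|_2,\qquad\|\tau h-h\|_2\lesssim2^{-m/2}\|h\|_2\quad\text{if }h=\E_{s-m+1}h.
\end{equation}
To see this, note that $b$ is constant at generation $s+m$ and has mean zero at generation $s-m$. So in each case only boundary intervals contribute, and their relative length is $O(2^{-m})$.

Put $m_k=\lfloor k/C_1\rfloor$. By \eqref{two} and \eqref{shift}, $\|T_k^0\vec g-U_k^{m_k}\|_1\le\omega(2^{m_k})|F|$. The sum over $k\ge C_1m$ is acceptable. By telescoping in the level, it remains to prove the lemma for $U_k^m-U_k^{m-1}$ in place of $T_k^0\vec g-U_k^m$.

\step{Step II: Consecutive levels.} Telescope the products. By \eqref{shift}, the $j$-th factors of $U_k^m$ and $U_k^{m-1}$ differ by
\begin{equation}\label{diff}
\tau(\E_{s+m}-\E_{s+m-1})g_j+O_{L^2}(2^{-m/2}\|b_{j,k}\|_2).
\end{equation}
Expand the other factors as $\sA+\sB$. If at least one $\sB$ occurs, then \eqref{shift} and \eqref{two} bound the $L^1$ norm of the term by $\omega(2^m)\sum_i\|b_{i,k}\|_2^2$. This sums over $k$ to $\omega(2^m)|F|$.

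The remaining term is $d_k\prod_{i\ne j}\sA_{i,k}$, with each $\sA$ at level $m$ or $m-1$. Here $d_k$ is the integral of \eqref{diff} against $\cK_k$. After rescaling, the image of $\cK_k$ under $\g_j$ has a density of bounded variation. Integration by parts therefore gives $\|d_k\|_2\lesssim2^{-m/2}\|b_{j,k}\|_2$.

The functions $u_k=d_k\prod_{i<j}\sA_{i,k}$ lie in the range of $\E_{s+2m}-\E_{s-2m}$. So they split into $O(m)$ sequences of martingale differences. By Doob's inequality, all their sums over intervals are at most $2^{-m/4}$ outside a set of measure $Cm^32^{-m/2}|F|$. Now insert the factors $\sA_{i,k}$, $i>j$, one at a time, using Lemma \ref{abel} with $a=a^*=1$. Each costs a factor $Cm^3$.

No cancellation of $\cK_k$ was used, so the proof applies to $\cK_k^+$ as well.
\end{proof}

\subsection{Proof of Proposition \ref{tree}}
By Lemma \ref{model} it suffices to treat the model. Put
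$$G_k^i=\prod_{j\le i}(\sA_{j,k}+\sB_{j,k}),\qquad u_k^i=\int G_k^i\,\cK_k,\qquad\tilde c_k^i=\int G_k^{i-1}\,b_{i,k}(\cdot+\g_i(t))\,\cK_k(t)\,dt.$$
Then $u_k^n=U_k^m$. In the notation of Lemma \ref{M},
\begin{equation}\label{rec}
u_k^i=\sA_{i,k}u_k^{i-1}+c_k^i,\qquad\Big|\sum_{k\in J}u_k^0\Big|\lesssim1.
\end{equation}
The last bound is the cancellation of $\cK$. We estimate the sums of $u_k^i$ over all subintervals of $J$ by induction on $i$. The set $\Omega(\vec g)$ collects the $O(1)$ exceptional sets from Lemmas \ref{model}--\ref{abel} that we use.

\step{Proof of (b).} Let $k\in J$ and $s_j(k)-2m\le r\le s_j(k)$. Some $k'$ within $Cm$ of $k$ has $r-C\le s_j(k')\le r$. Lightness at $k'$ gives
$$\fint_{I^*}|\E_{s_j(k)+m}g_j|\lesssim\delta$$
for the interval $I\ni x$ of generation $r$. So the atoms are small with $a=C\delta$ and $a^*=C$, and \eqref{abelh} holds. We also get $\fint_{I^*}|b_{j,k}|\lesssim\delta$. Since $|G_k^{j-1}|\lesssim1$, this gives $\E_r|\tilde c_k^j|(x)\lesssim\delta$ for these $r$. It also gives $|\tilde c_k^j|\lesssim\delta$ on all of $I_{j,k}(x)$, which covers $r>s_j(k)$.

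Apply Lemmas \ref{M} and \ref{abel} to \eqref{rec}, with $w=a^*=C$. Take $a=C\delta$ for $i=j$, and $a=C$ otherwise. Each step costs a factor $Cm^3$, and the step $i=j$ gains $\delta^{1/2}$.

\step{Proof of (a).} With $s=s_j(k)$, define positive operators
$$\cP_{j,k,t}=\E_{s-m}+\sum_{|r-s|\le2m}\E_r\,\tau\,(\E_{s+m}+\E_{s-m}),$$
and put
$$w_k^i=\int\prod_{j\le i}\cP_{j,k,t}|f_j|\ \cK_k^+(t)\,dt.$$
Then $w_k^i$ dominates $\int|G_k^i|\cK_k^+$. It also dominates $\E_r|\tilde c_k^i|$ for $|r-s_i(k)|\le2m$. We claim that, outside a set $\Omega$ of the stated size,
\begin{equation}\label{w}
Mf_i\le\sigma_i\quad\text{and}\quad w_k^i\le w_i:=2(Cm)^i\sigma_1\cdots\sigma_i\qquad\text{for all }i,k.
\end{equation}
Here $M$ is the Hardy--Littlewood maximal operator, so the first bound is standard.

We prove the second by induction on $i$. If $\sigma_i\ge1$, the step is immediate. Otherwise, take the dyadic Calder\'on--Zygmund decomposition of $|f_i|$ at height $\sigma_i$, with bad parts $\beta_I$, and discard $\bigcup3I$. The good part contributes $O(m\sigma_iw_{i-1})$.

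Outside $3I$, the function $\cP_{i,k,t}\beta_I$ vanishes unless the generation of $I$ is within $2m$ of $s_i(k)$. This leaves $O(m)$ values of $k$. For each of them, the earlier factors are constant on $k$-atoms. So the contribution of $\beta_I$, restricted to $\{w_k^{i-1}\le w_{i-1}\}$, has $L^1$ norm $O(mw_{i-1}\|\beta_I\|_1)$. Chebyshev's inequality at height $m\sigma_iw_{i-1}$ removes a set of measure $O(m|F_i|/\sigma_i)$. This proves \eqref{w}.

Apply Lemma \ref{M} to $\one_{w_k^{i-1}\le w_{i-1}}\tilde c_k^i$, with $w=w_{i-1}$ and $a=a^*=Cm\sigma_i$. Apply Lemma \ref{abel} with $a=a^*=C\sigma_i$. By \eqref{rec} and induction, the sums of $u_k^i$ are $O(m^{4i}\sigma_1\cdots\sigma_i)$. Finally, Lemma \ref{model} for $(|f_j|)$ and $\cK_k^+$ gives $\cM_k\vec f\le w_k^n+\omega(2^m)$. \qed

\section{The quasi-Banach boundedness range}\label{END}

\subsection{Assembling the estimates: proof of Main Proposition \ref{mp}}
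Write $L_0$ for the parameter $L$ of the proposition. Fix an integer $A\ge2(B+3n+1)$. Discard the exceptional sets of Section \ref{INV}.

For each $L\ge L_0$, apply Proposition \ref{tree} with $m=\lfloor(L-1)/4\rfloor$ and $\delta=\delta_{L-1}$. Discard the sets $\Omega(\vec g)$ for all tuples of rows of levels at most $L$. There are at most $(LN_L)^n$ such tuples, so the total measure is $O_A(L_0^{1-A}|F|)$. For $L=L_0$, also discard $\Omega$. Fix a remaining point $x$ and a phase $P$.

\step{Step I: Sorting the scales.} Call $Q_j$ \emph{$L$-available at $k$} if it is $(c_*\delta_{L'},L')$-heavy for $f_j$ on $I_{j,k'}(x)$ for some $L',k'$ with
$$L_0\le L'\le L,\qquad k'\ge C_1L',\qquad\alpha_j(k'-k)\ge0.$$
Let $\cJ_L$ be the set of scales $k$ such that $\|P+\vec Q_x\|_k\le2^L$ for some tuple of polynomials that are $L$-available at $k$. These sets increase with $L$. By Theorem \ref{inverse},
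\begin{equation}\label{outside}
|T_k^P\vec f(x)|\le\delta_L\qquad\text{if }k\ge C_1L\text{ and }k\notin\cJ_L.
\end{equation}

Suppose $\cJ_L\ne\emptyset$, and let $k^-\le k^+$ be its extreme elements. Take $Q_j$ from the tuple for $k^+$ if $\alpha_j>0$, and from the tuple for $k^-$ if $\alpha_j<0$. The terms of $P+\vec Q_x$ with positive exponents involve only the first group, and they decay geometrically as $k$ decreases. The terms with negative exponents involve only the second group, and they decay geometrically as $k$ increases. In particular $\cJ_L=[k^-,k^+]$.

Replace each $Q_j$ by the nearby polynomial given by Lemma \ref{select}, keeping the same name. We obtain rows $g_j$, of levels at most $L$, such that for all $k\in\cJ_L$
\begin{equation}\label{follow}
g_j=f_je^{-iQ_j}\ \text{ on }I_{j,k}(x)^*,\qquad\|P+\vec Q_x\|_k\le2^{2L-c\min(k^+-k,\,k-k^-)}.
\end{equation}

Let $J\subset\cJ_L\cap[C_1L,\infty)$ be an interval. Remove $CL$ scales from each end, and call the result $J^\circ$. By \eqref{demod} and \eqref{follow},
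\begin{equation}\label{totree}
\Big|\sum_{k\in J^\circ}T_k^P\vec f(x)\Big|\le\Big|\sum_{k\in J^\circ}T_k^0\vec g(x)\Big|+2^{-L}.
\end{equation}
Note that \eqref{follow} makes the phase small on both half-lines at once. This is the role of the parity condition.

\step{Step II: The first level.} Let $L=L_0$. Proposition \ref{tree}(a) bounds both \eqref{totree} and the removed terms. Thus
$$\Big|\sum_{k\in J}T_k^P\vec f(x)\Big|\lesssim L_0^{4n}\prod_j\sigma_j+\omega(2^{L_0}).$$
For the $O(L_0)$ removed terms we used the bound $\cM_k\vec f\le w_n+\omega(2^m)$ from the proof of (a), where $w_n\lesssim L_0^n\prod_j\sigma_j$.

\step{Step III: The higher levels.} Let $L>L_0$, and suppose that $J$ is disjoint from $\cJ_{L-1}$. By \eqref{outside}, each single term is at most $\delta_{L-1}$.

For $k\in J^\circ$ we have $\|P+\vec Q_x\|_k\le1$ but $k\notin\cJ_{L-1}$. So some $Q_j$ is not $(L-1)$-available at $k$. For fixed $j$, the scales where this happens form a half-line. Hence $J^\circ$ splits into at most $n$ intervals, each with a fixed such $j$. On each of them, the zero polynomial is $(c_*\delta_{L-1},L-1)$-light for $g_j$ on $I_{j,k}(x)$.

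Remove $CL$ more scales from the ends of these intervals, and apply Proposition \ref{tree}(b). We get
$$\Big|\sum_{k\in J}T_k^P\vec f(x)\Big|\lesssim L\delta_{L-1}+L^{3n}\delta_{L-1}^{1/2}+\omega(2^L)\lesssim_AL^{-B-1}.$$

\step{Step IV: Summation.} A truncated integral in \eqref{C} is a sum of $T_k^P\vec f(x)$ over an interval of scales, plus at most two incomplete scales. For $k<C_1L_0$ we bound each term by $C\cM_k\vec f(x)$. Incomplete scales with $k\ge C_1L_0$ are covered by Proposition \ref{tree}(a).

By \eqref{outside}, the scales with $k\notin\cJ_{\lfloor k/C_1\rfloor}$ contribute $O(L_0^{1-A})$. Assign every other scale to the least $L$ with $k\in\cJ_L$. Then $k\ge C_1L$, and the scales assigned to $L$ form at most two intervals. Apply Steps II and III and sum over $L$. \qed

\subsection{Proof of Main Theorem \ref{main}}

\step{Step I: Restricted weak type with a small loss.} Let $(1/p_j)\in\mathcal R$, $|f_j|\le\one_{F_j}$ and $\lambda>0$. Put
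$$\Xi=\lambda^{-r}\prod_j|F_j|^{r/p_j},\qquad\mu_j=|F_j|/\Xi,\qquad Y=\max_j\max(\mu_j,1/\mu_j).$$
Then $\lambda=\prod_j\mu_j^{1/p_j}\ge Y^{-n}$ and $|F|\le nY\Xi$. Given $0<\ep<1$, apply Main Proposition \ref{mp} with
$$B=n/\ep,\qquad L=\lceil C_\ep Y^\ep\rceil,\qquad\sigma_j=cL^{-4}\mu_j^{1/p_j}.$$
For $C_\ep$ large and $c$ small, we have $\sigma_j\ge2^{-L/5}$, and the last two terms of the pointwise bound total at most $\lambda/2$. If $\sigma_j<1$, then $|F_j|/\sigma_j\le|F_j|\sigma_j^{-p_j}\lesssim L^{4p_j}\Xi$. The term containing the $\cM_k$ exceeds $\lambda/2$ on a set of measure $O(L^{1+r}\Xi)$. Hence
\begin{equation}\label{loss}
|\{\cC\vec f>\lambda\}|\lesssim_\ep Y^{C\ep}\,\Xi,
\end{equation}
where $C$ depends on $\vec p$ but not on $\ep$.

\step{Step II: Removing the loss.} Put $1/\tilde p_j=1/p_j-\eta\sgn(\log\mu_j)$. Choose $\eta>0$ so small that these finitely many tuples lie in $\mathcal R$. The corresponding quantities satisfy
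$$\widetilde\Xi=\Xi\exp\Big(-\eta\tilde r\sum_j|\log\mu_j|\Big)\le\Xi\,Y^{-\eta\tilde r},\qquad\widetilde Y\le Y^C.$$
So \eqref{loss} for the new tuple, with $\ep$ small, gives $|\{\cC\vec f>\lambda\}|\lesssim\Xi$.

Thus $\cC$ is of restricted weak type throughout the open set $\mathcal R$. Linearize the suprema. The multilinear Marcinkiewicz theorem \cite{GLLZ} turns restricted weak type on an open set of H\"older tuples into strong type on that set. This proves \eqref{bound} on $\mathcal R$.

\step{Step III: The range $r>\frac12$.} We recall the standard single-scale argument (compare \cite{LX,GLZ}). Fix $i\ne j$ and a sign of $t$, and bound all other functions in $L^\infty$. Rescale so that $t\in[1,2]$ and $\max(\ell_i,\ell_j)=1$.

The Jacobian $D=\ell_i\g_i'-\ell_j\g_j'$ of $(x,t)\mapsto(y_i,y_j)$ satisfies $|D|+|D'|\gtrsim1$. So $\{|D|\sim\ep\}$ consists of $O(1)$ intervals of length $O(\ep)$. Restrict $t$ to one of them, and restrict $x$ to an interval of length $\ep$. Changing variables bounds the $L^1$ norm of the average by $C\ep^{-1}$ times the $L^1$ norms of $f_i$ and $f_j$ on two intervals of length $O(\ep)$.

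By Cauchy--Schwarz, first on each $x$-interval and then in the sum over them, this piece maps $L^1\times L^1$ to $L^{1/2}$ with norm $O(1)$. On $L^\infty\times L^\infty$ its norm is $O(\ep)$. Interpolate by H\"older's inequality and sum over dyadic $\ep$. We get uniform bounds for $\cM_k$ at $1/p_i=1/p_j=\theta$, for every $\theta<1$.

Minkowski's inequality gives the range $r\ge1$. By convexity, $\mathcal R$ contains all points of $(0,1)^n$ with $\sum_j1/p_j<2$. \qed

\subsection{Proof of Corollary \ref{iff}}
If $\alpha_3\notin\{\alpha_1,\alpha_2\}$, the pair is coherent by Remark \ref{examples}. Suppose that $\alpha_3=\alpha_i$ and that neither (1) nor (2) holds. If $\alpha_j\ne2\alpha_i$, take $W=V$ and $(D_i,D_j)=(1,0)$. If $\alpha_j=2\alpha_i$, take $W=\operatorname{span}\{\g_i,\g_i^2\}$ and $(D_i,D_j)=(2,1)$. In both cases the pair is coherent.

Conversely, in case (1) take $f_i(y)=e^{i\mu y}$ and $f_j=1$, and choose $P$ to cancel $\mu\g_i$ for $t>0$. If (2) holds but (1) does not, take $f_i(y)=e^{i\mu y^2}$ and $f_j(y)=e^{i\mu'y}$, where $\mu\g_i^2+\mu'\g_j=0$ for $t>0$. In this case choose $P=-2\mu x\g_i$.

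In both cases the product $f_1(x+\g_1)f_2(x+\g_2)e^{iP}$ equals a unimodular $c(x)$ for $t>0$. For $t<0$ it equals $c(x)e^{ic'\mu|t|^\beta}$, with $c',\beta\ne0$. So its integral against $dt/t$ over $1<|t|<b$ has modulus tending to $\log b$ as $\mu\to\infty$.

Cut off $f_1,f_2$ to $[-2R,2R]$, with $R$ large in terms of $b$. For large $\mu$ we get $\cC\vec f\ge\frac12\log b$ on $[-R,R]$. Since $b$ is arbitrary, \eqref{bound} fails. \qed

\end{document}
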